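\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\U}{\mathsf{U}}
\renewcommand{\S}{\mathsf{S}}
\newcommand{\PV}{\mathsf{PV}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\newcommand{\coNEXP}{\mathsf{coNEXP}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\Ppoly}{\mathsf{P/poly}}
\newcommand{\Acc}{\mathit{Acc}}
\newcommand{\Sol}{\mathit{Sol}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\hS}{\hat\Sigma^{1,b}_1}
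\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{\bf On the Independence of Lower Bounds\\ for Non-Deterministic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the question whether $\NEXP=\coNEXP$ is independent of the
bounded arithmetic~$\V^0_2$. The result is unconditional. It survives adding
the pigeonhole principle, the modular counting principles, and all true
sentences stating that an exponential-time machine accepts every input. The
main step is a model in which the exponential hierarchy collapses to~$\NEXP$.
The same method shows that the theory is consistent with barely
superpolynomial non-deterministic upper bounds, such as
$\coNP\subseteq\NTIME(n^{O(\log\log\log n)})$. These results come from a
coding theorem: one fixed machine can be made to accept any prescribed set of
sufficiently long numbers of a countable model, without changing the numbers.
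The proof uses a switching lemma for flows modulo many primes at once.
\end{abstract}

\section{Introduction}

Bounded arithmetics are weak theories of arithmetic whose induction axioms
are limited to properties of a given computational complexity. The standard
examples are Buss' theories~\cite{Buss}
\[
\S^1_2\subseteq\T^1_2\subseteq\cdots\subseteq\T_2\subseteq\V^0_2\subseteq\U^1_2\subseteq\V^1_2 .
\]
The theory $\T_2$ has induction for the polynomial hierarchy and proves much
of known complexity theory. The theory $\V^0_2$ adds variables for bounded
sets. These serve as strings of exponential length, so $\V^0_2$ can speak
about~$\NEXP$.

Two questions about these theories have been pursued since the 1990s.
Razborov~\cite{Raz1} asked whether conjectured lower bounds are
\emph{unprovable} in them, which would delimit the available techniques.
Kraj\'i\v{c}ek~\cite{Kra} asked whether they are \emph{consistent} with them,
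which is often read as evidence that they are true. Two positive answers, for
one conjecture and one theory, make an \emph{independence} result. To our
knowledge, no standard conjecture about complexity classes has been shown
unconditionally independent of a theory containing~$\S^1_2$. This paper gives
such a result.

\subsection{Previous results}

On the side of consistency, Atserias, Buss and M\"uller~\cite{ABM} proved
that $\V^0_2$ is consistent with $\NEXP\not\subseteq\Ppoly$. They use Ajtai's
model~\cite{Ajt1}, in which the pigeonhole principle fails. Thapen~\cite{Tha}
extended the argument to $\NEXP\neq\coNEXP$ and to a stronger theory.
Atserias and M\"uller~\cite{AM} proved that $\S^1_2$ is consistent with
$\mathsf{EXP}\not\subseteq\Ppoly$.

On the side of unprovability, the closest results concern weaker theories.
Cook's theory $\PV$ does not prove superpolynomial lower bounds for extended
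Frege systems~\cite{KP,CU}; the models showing this give no fixed polynomial
upper bound. Pich and Santhanam~\cite{PS} and Li and Oliveira~\cite{LO} showed
that fragments of $\T_2$ do not prove certain subexponential average-case
lower bounds. Under hardness assumptions there are results of
Razborov~\cite{Raz2} on circuit lower bounds and of Chen, Rothblum and
Tell~\cite{CRT} on $\NP\neq\mathsf{PSPACE}$. Chen, Li and Oliveira~\cite{CLO}
come near independence for intuitionistic~$\S^1_2$, but their unprovable upper
and lower bounds do not concern the same language and exponent.

It is not clear how to construct a model of $\V^0_2$ with a collapse
at~$\NEXP$. A model of $\V^0_2$ in which $\NEXP$ has small witness circuits
already contains a model of~$\V^1_2$~\cite[Section~6]{ABM}, a theory far
beyond the known forcing methods. The collapse $\NEXP=\coNEXP$ escapes this
obstacle, because $\V^0_2$ has no induction for predicates in
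$\NEXP\cap\coNEXP$.

\subsection{New independence results}

We use the notation of~\cite{ABM}. A $\Sigma^{1,b}_0$-formula has bounded
number quantifiers and no set quantifiers. A $\hS$-formula has in addition one
leading existential set quantifier~$\exists_2Y$. A
$\Sigma^{1,b}_\infty$-formula may have arbitrary set quantifiers. We always
display all free variables. In the standard model, the $\hS$-formulas
$\varphi(x)$ define~$\NEXP$ and the $\Sigma^{1,b}_\infty$-formulas
$\varphi(x)$ define the exponential hierarchy. Our results hold for the
following extension of~$\V^0_2$.

\begin{definition}\label{def:theory}
The theory $\V^*$ consists of $\V^0_2$ and the following axioms.
\begin{enumerate}\itemsep=0pt
\item[(a)] The pigeonhole principle: no set codes an injection from $[0,x+1)$
into $[0,x)$.
\item[(b)] For every standard $q\ge2$, the counting principle modulo~$q$: if
$q\nmid x$, then no set codes a map from $[0,x)$ to itself under which every
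point has period exactly~$q$.
\item[(c)] All true sentences $\forall\bar x\,\varphi(\bar x)$ with
$\varphi\in\hS$.
\end{enumerate}
\end{definition}

The axioms (c) are those considered by Thapen~\cite{Tha}. They include all
true $\Pi_1$-sentences of the number sort, and they imply that deterministic
exponential-time machines have computations on all number inputs.

Let $M_0$ be the universal $\NEXP$-machine of~\cite{ABM}. It accepts
$\langle N,z,t\rangle$ if the non-deterministic machine $N$ accepts $z$ within
$t$ steps. Let $\Acc(x)$ be the $\hS$-formula stating that $M_0$ has an
accepting computation on~$x$. Let $t_c(z)$ be a term for $2^{(|z|+2)^c}$.

\begin{definition}\label{def:kappa}
For $c\in\N$ set
\[
\kappa^c\ :=\ \exists N\,\exists e\,\forall x\ \Big(\neg\Acc(x)\leftrightarrow
\Acc\big(\big\langle N,\langle e,x\rangle,t_c(\langle e,x\rangle)\big\rangle\big)\Big).
\]
\end{definition}

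This says that some machine $N$, given one constant $e$ for all input lengths,
accepts the complement of a $\NEXP$-complete problem in exponential time. So
$\NEXP=\coNEXP$ if and only if $\kappa^c$ is true for some~$c$. Our main
result is:

\begin{theorem}\label{thm:main}
The statement $\NEXP=\coNEXP$ is independent of~$\V^*$, and hence
of~$\V^0_2$:
\begin{enumerate}\itemsep=0pt
\item[(a)] $\V^*+\kappa^c$ is consistent for some $c\in\N$;
\item[(b)] $\V^*+\{\neg\kappa^c\mid c\in\N\}$ is consistent.
\end{enumerate}
\end{theorem}

Part (b) is the easier half. For $\V^0_2$ with the axioms (c), and with a
standard machine in place of the quantified $N$ and~$e$, it is Thapen's
theorem. Part (a) follows from a collapse of the entire exponential hierarchy.

\begin{theorem}\label{thm:collapse}
There are a model of $\V^*$ and a length $n$ in it with the following
property. For every $\Sigma^{1,b}_\infty$-formula $\varphi(x)$ there is a
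$\hS$-formula $\psi(e,x)$ such that the model satisfies
\[
\forall x\,\big(\varphi(x)\leftrightarrow\psi(2^n,x)\big)
\quad\text{and}\quad
\forall x\,\big(|x|\ge n\to(\varphi(x)\leftrightarrow\psi(0,x))\big).
\]
\end{theorem}

By the second equivalence, a standard machine without advice works on all
sufficiently long inputs. Some parameter or threshold is necessary unless
$\NEXP=\coNEXP$ is true, since every model evaluates these formulas correctly
on standard inputs.

Next we bring the upper bound close to~$\NP$. Call $g:\N\to\N$
\emph{admissible} if it is non-decreasing and unbounded, $g(m)$ is computable
in time polynomial in~$m$, and $1\le g(m)\le m$ for $m\ge1$. Suitably rounded
iterated logarithms are examples. \emph{Explicit} machines are those whose
resource bounds are provable in a weak base theory~\cite[Section~3.1]{ABM}.

\begin{theorem}\label{thm:ntime}
For every admissible $g$ there are a model of $\V^*$ and a length $n$ in it
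with the following property. For every $\hS$-formula $\varphi(x)$ there is an
explicit non-deterministic machine with running time $|x|^{O(g(|x|))}$ that,
in the model, accepts an input $x$ with $|x|\ge n$ if and only
if~$\varphi(x)$.
\end{theorem}

In particular, $\V^*$ is consistent with a propositional proof system in which
all long tautologies have proofs of size $n^{O(\log\log\log n)}$. Taking
$\varphi=\Acc$ shows that $\V^*$ does not prove even a very weak form of the
non-deterministic time hierarchy theorem: there is a machine with this running
time for which $\V^*$ cannot prove that it disagrees with $M_0$ on arbitrarily
long inputs.

These theorems bear on the reading of consistency as evidence. Thapen
suspected that $\V^0_2$ is poorly equipped to reason about set quantifiers.
Theorem~\ref{thm:main} shows that for $\NEXP$ versus $\coNEXP$ the evidence is
symmetric, and Theorem~\ref{thm:ntime} provides the same evidence for a
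collapse known to be false.

\subsection{Coding by counting principles}

All three theorems come from one construction, which gives complete control
over the language of a fixed machine.

\begin{theorem}\label{thm:coding}
For every admissible $g$ there are an explicit non-deterministic machine $N$
with running time $|x|^{O(g(|x|))}$, a countable model $M$ of~$\T_2$, and a
length $n$ in~$M$ with the following property. For every set
$X\subseteq\{x\in M\mid |x|\ge n\}$ there is an expansion $(M,\X)\models\V^*$
in which $X$ is the set of inputs of length at least $n$ that $N$ accepts.
\end{theorem}

The set $X$ need not be definable in any sense. The machine associates with
$x$ a list of primes, and accepts if it can guess a violation of counting
modulo each of them. We add such violations exactly for the lists of the
members of~$X$. For a collapse, $X$ must record truths of the very model under
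construction. This circle is broken by a closure property: violations attached
to long inputs add no new short sets.

The plan is modelled on the coding of sets into the continuum function by
Easton forcing~\cite{Eas,McA}. The statement of Theorem~\ref{thm:coding} also
resembles Kripke's flexible formulas~\cite{Kri}. For fixed primes, the
independence of the counting principles is due to Ajtai~\cite{Ajt2}, with an
algebraic proof in~\cite{BIKPP}; see~\cite{BP} for independence from the
pigeonhole principle. We need nonstandardly many nonstandard primes at once,
on structures of very different sizes, together with the closure property.
Section~\ref{sec:switch} proves a weighted switching lemma for this purpose.
Section~\ref{sec:forcing} builds the models, and Sections~\ref{sec:nexp}
and~\ref{sec:ntime} derive the theorems.

\section{A switching lemma for flows}\label{sec:switch}

This section is finite combinatorics. Restrictions that project a Tseitin
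system onto a smaller one were used in~\cite{PRST,Has}, and the random choice
of one live copy of each vertex follows H\aa stad~\cite{Has}. We are free to
design the graphs, and this makes the proof short.

\subsection{Preliminaries: networks}

A \emph{network} is a finite directed graph without loops, in which every
vertex is incident with one, two or three edges, together with moduli and
charges. Each connected component, ignoring directions, has a prime
\emph{modulus}. We write $p_v$ for the modulus at the vertex~$v$. Each vertex
has a \emph{charge} $\chi(v)\in\F_{p_v}$.

An \emph{assignment} $x$ gives each edge a value in the field of its
component. The \emph{defect} of $v$ under $x$ is
\[
\chi(v)-\sum_{f\text{ leaves }v}x(f)+\sum_{f\text{ enters }v}x(f).
\]
A partial assignment that covers the edges at $v$ \emph{satisfies} $v$ if the
defect is zero, and \emph{violates} $v$ otherwise. The defects in a component
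always sum to its total charge.

If a set of vertices contains no whole component, then the equations at its
vertices are linearly independent. Indeed, the coefficients of a linear
dependence, extended by zero, must agree at the two ends of every edge.

A \emph{conjunction} $C$ is a partial assignment, and its \emph{width} is the
size of its domain. It is \emph{true} under the assignments that extend it. A
\emph{DNF} is an ordered list of conjunctions. A \emph{decision tree} queries
values of edges, never twice on a branch, so its branches are conjunctions.

\subsection{Restrictions}

Let $H$ be a graph with moduli as above. Let $\Delta_v\ge2$ be integers that
are constant on each component. The \emph{blow-up} $H[\Delta]$ has, for every
vertex $v$ of $H$ and every $k<\Delta_v$, a \emph{gadget} $(v,k)$. This is a
directed path whose vertices are the tuples $(v,k,e,k')$, in lexicographic
order, where $e$ is an edge at $v$ and $k'<\Delta_v$. Further, for every edge
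$e$ from $u$ to $v$ and all $k,k'$, there is an edge from $(u,k,e,k')$ to
$(v,k',e,k)$, called a \emph{link}. Degrees are again between one and three.
The components of $H[\Delta]$ correspond to those of~$H$, and they keep their
moduli.

Let $G=H[\Delta]$ be equipped with charges. A \emph{restriction} is a pair
$\rho=(\iota,\alpha)$. The function $\iota$ selects for every vertex $v$ of
$H$ a \emph{live} gadget $(v,\iota(v))$. Vertices in live gadgets and edges
between such vertices are live, and everything else is \emph{dead}. The second
entry $\alpha$ is an assignment to the dead edges that satisfies all dead
vertices. By linear independence, every $\iota$ has the same positive number
of choices for~$\alpha$.

Exactly one link over each edge $e$ of $H$ is live. Given an assignment $y$
for~$H$, define an assignment $\rho(y)$ for $G$ as follows. It agrees with
$\alpha$ on dead edges, and gives the value $y(e)$ to the live link over~$e$.
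Along each live gadget it takes the unique values that satisfy all vertices of
the gadget except possibly the last. Give $v$ as its charge the defect of the
last vertex of $(v,\iota(v))$ under~$\rho(0)$. This makes $H$ a network.

An edge \emph{touches} the gadgets containing its ends. For a conjunction $C$
over~$G$, let $W(C)$ be the set of vertices of $H$ whose live gadget is
touched by an edge of~$C$. For a set $W$ of vertices of~$H$, let $E(W)$ be the
set of edges incident with~$W$. The definitions give three properties; for the
first, sum the defects over a gadget.

\begin{enumerate}\itemsep=0pt
\item[(R1)] Under $\rho(y)$, the last vertex of $(v,\iota(v))$ has the defect
that $v$ has under~$y$. All other vertices of $G$ are satisfied.
\item[(R2)] The values of $\rho(y)$ on the edges of $C$ depend only on the
values of $y$ on $E(W(C))$.
\item[(R3)] Adding a given amount to $y(e)$, for an edge $e$ between $u$
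and~$v$, changes $\rho(y)$ by a vector that depends only on $e$, the amount,
$\iota(u)$ and~$\iota(v)$.
\end{enumerate}

By (R2) it makes sense to say that an assignment covering $E(W(C))$
\emph{makes $C$ true}. The \emph{pull-back} of $C$ is the list of all
assignments to $E(W(C))$ that make $C$ true. The pull-back of a DNF is the
concatenation of these lists. This multiplies width by at most six. A decision
tree is pulled back by replacing each query with queries to the corresponding
set $E(W)$, skipping repetitions. The branches of the new tree are exactly the
conjunctions in the pull-backs of the old branches.

\subsection{Switching}

Fix a DNF $F$ over $G$ and a restriction~$\rho$. A \emph{state} is a pair
$(W,\pi)$, where $W$ is a set of vertices of $H$ and $\pi$ is an assignment
to~$E(W)$. A conjunction $C$ is \emph{compatible} with the state if some
extension of $\pi$ to $E(W\cup W(C))$ satisfies all vertices in $W\cup W(C)$
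and makes $C$ true.

The \emph{canonical tree} of $F$ under $\rho$ is a decision tree over~$H$. It
starts in the state $(\emptyset,\emptyset)$ and acts as follows in a state
$(W,\pi)$. If no conjunction of $F$ is compatible, it outputs~$0$. Otherwise
let $C$ be the first compatible one. If $W(C)\subseteq W$, it outputs~$1$. If
not, it adds $W(C)$ to~$W$, queries the new edges of $E(W)$, and continues.
Put
\[
\|W\|:=\prod_{v\in W}\Delta_v .
\]

\begin{lemma}[Switching Lemma]\label{lem:switch}
Let $F$ have width at most $w\ge1$, and assume
\begin{equation}\label{eq:cond}
\sum_{v\in H}16\,w\,p_v^9\,\Delta_v^{-1/32}\le1 .
\end{equation}
For $s>1$, the canonical tree of $F$ reaches a state with $\|W\|\ge s$ for at
most an $s^{-1/32}$ fraction of all restrictions.
\end{lemma}

\begin{proof}
We use an encoding in the style of Razborov~\cite{Raz1}. Let
$\rho=(\iota,\alpha)$ be a restriction for which such a state $(W,\pi)$ is
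reached, say after $r$ rounds. In round $i$ the tree selects a
conjunction~$C_i$, adds a non-empty set $W_i$ of new vertices, and receives
answers $\pi_i$ on a set $E_i$ of new edges. By compatibility, there is an
assignment $\sigma_i$ to $E_i$ such that $\pi_1\cdots\pi_{i-1}\sigma_i$
satisfies $W_1\cup\cdots\cup W_i$ and makes $C_i$ true.

\medskip
\emph{Selecting rounds.} For $J\subseteq\{1,\ldots,r\}$, let $U$ consist of
the vertices $u$ such that $u\in W_i$ for some $i\in J$, and $u$ has no
neighbor in any $W_{i'}$ with $i'\in J$ and $i'<i$. Degrees are at most three.
So, for a uniformly random~$J$, each vertex of $W$ is in $U$ with probability
at least $1/16$. Taking the expectation of $\log\|U\|$, we can fix $J$ with
\begin{equation}\label{eq:U}
\|U\|\ge\|W\|^{1/16}.
\end{equation}

Let $\tau$ be the assignment for $H$ that equals $\sigma_i$ on $E_i$ for
$i\in J$, equals $\pi_i$ on $E_i$ for $i\notin J$, and is zero elsewhere. It
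satisfies every $u\in U$. Indeed, if $u\in W_i$, then each edge at $u$ is in
$E_i$ or in some $E_{i'}$ with $i'<i$ and $i'\notin J$. Hence $\tau$ agrees
with $\pi_1\cdots\pi_{i-1}\sigma_i$ on the edges at~$u$.

\medskip
\emph{Transcripts.} List the vertices of $W$ round by round. For $v\in W_i$
write a record that contains:
\begin{enumerate}\itemsep=0pt
\item[--] the vertex $v$, and two bits telling whether $v$ ends its round and
whether $i\in J$;
\item[--] the values of $\sigma_1\cdots\sigma_r$ and of $\pi$ on the edges
at~$v$;
\item[--] the position, among the at most $2w$ ends of edges of~$C_i$, of one
that lies in $(v,\iota(v))$.
\end{enumerate}
For a given $v$ there are at most $8wp_v^6$ records. The sequence of records
is the \emph{transcript} of~$\rho$. It determines $J$, $U$, $\tau$ and all
$W_i,E_i,\sigma_i,\pi_i$.

\medskip
\emph{Decoding.} We claim that $\rho$ is determined by its transcript, the
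values of $\iota$ outside~$U$, and the assignment~$\rho(\tau)$.

Let $y_i$ agree with $\pi$ on $E_1\cup\cdots\cup E_{i-1}$ and with $\tau$
elsewhere, so $y_1=\tau$. Suppose we know $\rho(y_i)$ and the values of
$\iota$ on $W_1\cup\cdots\cup W_{i-1}$. If $i\notin J$, then $y_{i+1}=y_i$ and
$W_i\cap U=\emptyset$, so there is nothing to do.

Let $i\in J$. Consider the conjunctions of $F$ that are true under $\rho(y_i)$
and touch no gadget containing a vertex violated by~$\rho(y_i)$. By (R1),
$C_i$ is one of them, since $y_i$ extends $\pi_1\cdots\pi_{i-1}\sigma_i$.
Again by (R1), $y_i$ shows that each of them is compatible with the state
before round~$i$. So $C_i$ is the first of them, and we can find it. The
records now reveal $\iota$ on~$W_i$.

Each edge of $E_i$ has one end in $W_i$ and no end in an earlier round. Its
other end cannot be a vertex of $U$ from a later round, because $i\in J$. Thus
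we know $\iota$ at both ends, and (R3) gives $\rho(y_{i+1})$. After round $r$
we know all of~$\iota$. Finally, $\alpha$ is the part of $\rho(\tau)$ on the
dead edges. This proves the claim.

\medskip
\emph{Counting.} Fix a transcript. Let $\iota_0$ agree with $\iota$ outside
$U$ and be zero on~$U$. Since $\tau$ satisfies~$U$, the only vertices that
$\rho(\tau)$ can violate are the last vertices of the gadgets $(v,\iota_0(v))$
with $v\notin U$. Therefore $\rho(\tau)=\rho_0(y)$ for some restriction
$\rho_0=(\iota_0,\alpha_0)$ and some~$y$: read off $\alpha_0$ and $y$ from
$\rho(\tau)$. Moreover, $y$ agrees with $\tau$ outside~$E(U)$.

By the claim, $\rho_0$ and the values of $y$ on $E(U)$ determine~$\rho$. The
restrictions whose first entry vanishes on $U$ form a $1/\|U\|$ fraction of
all. Using \eqref{eq:U} and $\|W\|\ge s$, the fraction of restrictions with
the given transcript is at most
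\[
\|U\|^{-1}\prod_{u\in U}p_u^3\ \le\ s^{-1/32}\prod_{v\in W}p_v^3\,\Delta_v^{-1/32}.
\]
Sum this over all non-empty sequences of records. The result is at most
$s^{-1/32}\sum_{k\ge1}\eta^k$, where
$\eta=\sum_v8wp_v^9\Delta_v^{-1/32}$. By \eqref{eq:cond}, $\eta\le1/2$.
\end{proof}

\subsection{Local distributions}

A blow-up looks satisfiable to anyone who reads few edges. The next lemma is
the usual local consistency of Tseitin systems (cf.~\cite{BGIP,Gri}). We keep
track of the denominators.

\begin{lemma}\label{lem:local}
Let $G=H[\Delta]$ be a network and let $w<\Delta_v$ for all~$v$. One can
assign a number $\Pr[C]$ to every conjunction $C$ of width at most $w$ such
that:
\begin{enumerate}\itemsep=0pt
\item[(a)] $\Pr[C]$ is zero or the reciprocal of a product of powers of the
moduli, and $\Pr[\emptyset]=1$.
\item[(b)] $\Pr[C]=0$ if $C$ violates a vertex.
\item[(c)] Let $R$ be $\mathbb Q$, or $\mathbb Z/q$ with $q$ coprime to all
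moduli. On the $R$-span of the indicator functions $1_C$ of these conjunctions
there is a linear functional $\E$ with $\E[1_C]=\Pr[C]$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $H$ be connected, and fix adjacent vertices $u,v$ of~$H$. Let $S$ be
a set of at most $w$ edges of~$G$. Call a gadget over $u$ or $v$ \emph{free}
if no edge of $S$ touches it. An edge touches at most one gadget over $u$ and
at most one over~$v$, so there are free gadgets over both. Any two of them on
opposite sides are joined by a link outside~$S$. Hence all free gadgets lie in
one component of $G-S$.

Choose a vertex $z$ in a free gadget. The assignments satisfying all vertices
other than $z$ form a non-empty affine space. Take the uniform distribution on
it. Its marginal on $S$ does not depend on~$z$, because the defect can be
moved to another such vertex along a path avoiding~$S$. This marginal defines
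$\Pr[C]$ for $C$ with domain~$S$. For disconnected~$H$, multiply over the
components. Then (a) and (b) are clear.

A gadget that is free for a set is free for its subsets. So, for $C$ of width
less than $w$ and an edge $f$ outside its domain,
\begin{equation}\label{eq:add}
\Pr[C]=\sum_a\Pr[C\cup\{f\mapsto a\}].
\end{equation}
The functions $1_C$ for which $C$ does not take the value zero are linearly
independent over~$R$. To see this, take a minimal $C$ with non-zero
coefficient and evaluate at its extension by zeros. Define $\E$ on these
functions by $\E[1_C]:=\Pr[C]$. Since \eqref{eq:add} also holds for indicator
functions, induction on the number of zeros in $C$ shows that every $1_C$ is
in their span and has the required value.
\end{proof}

\section{Forcing failures of counting}\label{sec:forcing}

\subsection{Preliminaries: bounded arithmetic}

The theory $\V^0_2$ consists of the basic axioms for numbers, extensionality,
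boundedness of sets, and induction and bounded comprehension for
$\Sigma^{1,b}_0$-formulas with parameters of both sorts. We use symbols for
polynomial-time functions freely. The pairing function is polynomially bounded
and at least as large as its arguments. We need three facts
from~\cite[Sections~2.1, 3.4 and~4.1]{ABM}.

\begin{enumerate}\itemsep=0pt
\item[(A1)] For every $\Sigma^{1,b}_\infty$-formula $\varphi(x)$ there is
$d\in\N$ such that, provably in~$\V^0_2$, its set quantifiers can be
restricted to subsets of $[0,t_d(x))$.
\item[(A2)] Every $\hS$-formula $\psi(x)$ is $\V^0_2$-provably equivalent to
the acceptance of $x$ by an explicit non-deterministic machine. Its running
time is polynomial in $|x|$ and the bounds on the number quantifiers
of~$\psi$.
\item[(A3)] For every explicit $\NEXP$-machine $N$ and all sufficiently
large~$c$, the theory $\V^0_2$ proves that $N$ accepts $z$ if and only if
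$\Acc(\langle N,z,t_c(z)\rangle)$.
\end{enumerate}

\subsection{A sequence of networks}

Fix an admissible function~$h$. For $j\ge3$ put
\[
L_j:=j^{h(j)},\qquad D_j:=\lfloor\log_{130}h(j)\rfloor,\qquad
K_{j,i}:=L_j^{130^i}.
\]
Let $G_{j,0}$ be a path with $L_j$ vertices, and let
$G_{j,i+1}:=G_{j,i}[\Delta]$ with $\Delta=K_{j,i}^{64}$. A blow-up multiplies
the number of vertices by at most $3\Delta^2$. So the vertices of $G_{j,i}$
can be named, in mixed radix, by numbers below~$K_{j,i}$.

Let $G_j$ be the network on $G_{j,D_j}$ whose modulus is the $j$-th
prime~$p_j$, with charge $1$ at the vertex $0$ and charge $0$ elsewhere. No
assignment satisfies all its vertices. Its vertex names are below
$j^{h(j)^2}\le2^{j^3}$.

The edges at a vertex of $G_{j,i+1}$ can be computed from the edges at a
single vertex of~$G_{j,i}$. Thus, in time polynomial in~$j$, one can test a
name and list the edges at it. Coding an assignment by the set of its bits, we
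get a $\Sigma^{1,b}_0$-formula $\Sol(j,Y)$, with $j$ given in unary, stating
that $Y$ satisfies all vertices of~$G_j$.

\subsection{The generic assignment}

Fix a countable model $\N^*$ of true arithmetic and a nonstandard
$n\in\N^*$. An object is \emph{ground} if it is coded in~$\N^*$. A number is
\emph{small} if it is at most $n^k$ for some $k\in\N$. Let
\[
M:=\{a\in\N^*\mid |a|\text{ is small}\}.
\]
An \emph{index} is a small number $j\ge n$, and a \emph{support} is a ground
set of indices. For $j\ge n$, the number $D_j$ is nonstandard, and
$L_j\ge n^{h(n)}$ exceeds every small number. We apply
Section~\ref{sec:switch} inside~$\N^*$.

For $t\in\N$, let $G^t$ be the disjoint union of the graphs $G_{j,D_j-t}$ for
$n\le j\le2^n$. We call it \emph{stage~$t$}. It is a blow-up of~$G^{t+1}$.
Stage $0$ has the charges of the networks~$G_j$. We shall choose ground
restrictions $\rho_0,\rho_1,\ldots$, where $\rho_t$ maps assignments for
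$G^{t+1}$ to assignments for $G^t$ and determines the charges of~$G^{t+1}$. A
DNF or tree is \emph{over} a support $A$ if it mentions only components
$j\in A$. A tree is \emph{shallow} if it is ground and has small depth.
Finitely many pull-backs preserve small width and small depth.

A \emph{task} is a ground family $(F_a)_{a<b}$ of DNFs of small width, at some
stage $t$ and over some support~$A$, where $1\le b\in M$.

\begin{lemma}\label{lem:generic}
The $\rho_t$ can be chosen so that the following holds for every task
$(F_a)_{a<b}$ at a stage~$t$. There is $t'\ge t$ such that, after pulling back
to stage~$t'$, the canonical trees of all $F_a$ under $\rho_{t'}$ reach only
states with $\|W\|<(2b)^{32}$.
\end{lemma}

\begin{proof}
There are countably many tasks, and they do not depend on the charges. Assign
to each its own step $t'\ge t$. At that step apply Lemma~\ref{lem:switch} to
the components in~$A$. Component $j$ of $G^{t'+1}$ has at most $K$ vertices
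and has $\Delta=K^{64}$, for some $K\ge L_j$. So the sum in \eqref{eq:cond} is
at most $\sum_{j\in A}16wp_j^9/L_j$. This is less than~$1$, since $|A|$, $w$
and the $p_j$ are small. With $s=(2b)^{32}$, each $F_a$ excludes at most a
$1/(2b)$ fraction of the restrictions, so some restriction works for all~$a$.
Extend it arbitrarily to the other components.
\end{proof}

Fix such a sequence. We call the trees in the lemma the \emph{solution} of the
task. They are at stage $t'+1$ and over~$A$. Their depth is at most
$96\log_2(2b)$, so they are shallow. Since $\Delta\ge L_j^{64}$ on
component~$j$,
\begin{equation}\label{eq:closure}
\text{the solution queries only components $j$ with }L_j\le b .
\end{equation}

\begin{lemma}\label{lem:decide}
Let $F$ be a ground DNF of small width over a support. At some later stage,
the pull-back of $F$ either contains the empty conjunction or consists of
conjunctions that each violate a vertex. If $F$ lists all branches of a
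shallow tree, the first case holds.
\end{lemma}

\begin{proof}
Consider the task with $b=1$. Its solution never leaves the state
$(\emptyset,\emptyset)$. If it outputs~$1$, the empty assignment makes some
conjunction true, and we are in the first case. If it outputs~$0$, no
conjunction is compatible with $(\emptyset,\emptyset)$, and we are in the
second.

If $F$ lists all branches of a shallow tree, so does its pull-back. The
indicator functions of these branches sum to~$1$. By Lemma~\ref{lem:local},
one of them has $\Pr[C]>0$ and therefore violates no vertex.
\end{proof}

Thus every shallow tree over a support, at a stage~$t$, has a branch that is
true under $\rho_t(\rho_{t+1}(\cdots\rho_{s-1}(y)))$ for all~$y$, once
$s\in\N$ is large enough. Apply this to a tree with a single query. Every edge
$f$ of~$G^t$, in a component given by an index, eventually gets a constant
value. Call it~$\gamma_t(f)$.

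The assignment $\gamma_t$ is not ground. However, every shallow tree over a
support has a ground branch true under~$\gamma_t$, and hence has a
\emph{generic value}. In particular, the part of $\gamma_t$ on any small
ground set of such edges is ground. By (R2) we have
$\gamma_t=\rho_t(\gamma_{t+1})$ edge by edge. So pull-backs preserve generic
values of shallow trees and truth of DNFs of small width. We can therefore
move finitely many families of trees to a common stage, and we write $\gamma$
when the stage is clear.

\begin{lemma}\label{lem:truth}
The assignment $\gamma$ satisfies every vertex in a component given by an
index. If $(\Tr_a)_{a<b}$ is the solution of a task $(F_a)_{a<b}$, then
$\Tr_a$ has generic value $1$ if and only if $F_a$ is true under~$\gamma$.
\end{lemma}

\begin{proof}
By (R1), the defect of a vertex under $\rho_t(\cdots\rho_{s-1}(y))$ is either
identically zero or equal to the defect under $y$ of a fixed vertex of~$G^s$.
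The latter is not constant in~$y$. For large $s$ the defect is constant, so it
is zero.

Let $(W,\pi)$ be the last state on the branch of $\Tr_a$ that is true
under~$\gamma$. If the output is~$1$, then $\pi$ makes a conjunction true, so
$F_a$ is true under~$\gamma$. Conversely, suppose a conjunction $C$ of the
pulled-back $F_a$ is true under~$\gamma$. The part of $\gamma$ on
$E(W\cup W(C))$ is ground, extends~$\pi$, and satisfies $W\cup W(C)$. So $C$
is compatible with $(W,\pi)$, and the output is not~$0$.
\end{proof}

The next lemma says which counting arguments remain valid for generic values.

\begin{lemma}\label{lem:count}
Let $(f_a)_{a<b}$ be a ground family of shallow integer-valued trees at one
stage and over a support~$A$. Let $c$ be an integer of~$\N^*$.
\begin{enumerate}\itemsep=0pt
\item[(a)] If $\sum_af_a(y)=c$ for all ground~$y$, and all $f_a$ have
non-negative generic values, then $c\ge0$.
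\item[(b)] Let $q\in\N^*$ be coprime to $p_j$ for all $j\in A$. If
$\sum_af_a(y)\equiv c\pmod q$ for all ground~$y$, and all $f_a$ have generic
values divisible by~$q$, then $q\mid c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a branch of some $f_a$ \emph{bad} if its output is negative, in case~(a),
or not divisible by~$q$, in case~(b). The DNF of all bad branches is false
under~$\gamma$, so none of its pull-backs contains the empty conjunction. By
Lemma~\ref{lem:decide}, at some stage every bad branch of the pulled-back
trees violates a vertex. The identity for the sum still holds there.

Apply to it the functional of Lemma~\ref{lem:local} for the components in~$A$,
with $R=\mathbb Q$ or $R=\mathbb Z/q$. We get $c=\sum_a\E[f_a]$ in~$R$. Here
$\E[f_a]$ is the sum, over the branches $C$ of~$f_a$, of $\Pr[C]$ times the
output. Bad branches have $\Pr[C]=0$. So each $\E[f_a]$ is non-negative in
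case~(a) and zero in case~(b).
\end{proof}

\subsection{The models}

\begin{definition}
For a support~$A$, let $\X_A$ consist of the sets
\[
\{a<b\mid \Tr_a\text{ has generic value }1\},
\]
where $b\in M$ and $(\Tr_a)_{a<b}$ is a ground family of shallow Boolean trees
at one stage and over~$A$.
\end{definition}

Clearly $A\subseteq B$ implies $\X_A\subseteq\X_B$.

\begin{proposition}\label{prop:models}
Let $A$ be a support.
\begin{enumerate}\itemsep=0pt
\item[(a)] $(M,\X_A)\models\V^*$.
\item[(b)] A single set in $\X_A$ codes solutions of $G_j$ for all $j\in A$.
If $j\notin A$ is an index, then no $Y\in\X_A$ satisfies $\Sol(j,Y)$.
\item[(c)] If $Y\in\X_A$ and $Y\subseteq[0,b)$, where $1\le b\in M$, then
$Y\in\X_{A'}$ for $A':=\{j\in A\mid L_j\le b\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Proof of (a).} The cut $M$ is closed under polynomial-time functions, so
it satisfies the basic axioms. Extensionality and boundedness are clear.

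For comprehension, let $\varphi(\bar a)$ be a $\Sigma^{1,b}_0$-formula with
parameters from $(M,\X_A)$, and let $b\in M$. We claim that its truth values
for $\bar a<b$ are the generic values of a ground family of shallow trees
over~$A$. For atomic formulas this holds by definition. For Boolean
connectives, move the trees to a common stage and compose them. For
$\exists z{\le}t(\bar a)\,\psi(\bar a,z)$, let $F_{\bar a}$ list the branches
with output $1$ of the trees for $\psi(\bar a,z)$, for all $z\le t(\bar a)$.
This family is a task, and its solution works by Lemma~\ref{lem:truth}. The
claim, and with it comprehension, follows.

For induction it now suffices to consider a set $Y\in\X_A$ with $0\in Y$ and
$z\notin Y$. Binary search, with the trees for $Y$ as subroutines, is a
shallow tree. Its generic value is a number $a<z$ with $a\in Y$ and
$a+1\notin Y$. Hence $(M,\X_A)\models\V^0_2$.

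We turn to the axioms of Definition~\ref{def:theory}. Trees of depth zero show
that $\X_A$ contains all ground sets bounded in~$M$. A true sentence
$\forall\bar x\,\varphi(\bar x)$ with $\varphi\in\hS$ has ground witnesses
in~$\N^*$. For $\bar x\in M$ they can be bounded in~$M$, by (A1). So the
sentence holds.

If a function has its graph in~$\X_A$, then by comprehension the bits of its
values form a set in~$\X_A$. So its values are generic values of a ground
family of shallow trees. We may arrange that the outputs always lie in the
intended range.

Suppose $u:[0,x+1)\to[0,x)$ is an injection in~$\X_A$, and let $v$ be a left
inverse in~$\X_A$. For any two maps in opposite directions between finite
sets, the two compositions have equally many fixed points. Writing $[\cdot]$
for truth values, the trees for $u$ and $v$ therefore satisfy
\[
\sum_{a\le x}\big([v(u(a))=a]-1\big)+\sum_{a<x}\big(1-[u(v(a))=a]\big)=-1
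\]
on every ground assignment. Each summand is computed by a shallow tree and has
a non-negative generic value. This contradicts Lemma~\ref{lem:count}(a).

Finally, let $q\ge2$ be standard, and suppose all points have period exactly
$q$ under a map $u:[0,x)\to[0,x)$ in~$\X_A$. Under any map of a finite set to
itself, the number of points of period exactly $q$ is divisible by~$q$. So
\[
\sum_{a<x}[a\text{ does not have period exactly }q]\equiv x\pmod q
\]
on every ground assignment. The primes $p_j$ for $j\in A$ are nonstandard, so
Lemma~\ref{lem:count}(b) gives $q\mid x$.

\medskip
\emph{Proof of (b).} The bits of $\gamma_0$ on the components in $A$ are given
by trees of depth one. By Lemma~\ref{lem:truth} they code solutions.

Now suppose $j\notin A$ and $\Sol(j,Y)$ holds for some $Y\in\X_A$. For each
vertex of $G_j$ there is a shallow tree over $A$ that reads the relevant bits
of $Y$ and outputs the defect. On every ground assignment these outputs sum to
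the total charge~$1$, modulo~$p_j$. Their generic values are zero. This
contradicts Lemma~\ref{lem:count}(b) with $q=p_j$.

\medskip
\emph{Proof of (c).} For $a<b$, let $F_a$ list the branches with output $1$ of
the tree for $a\in Y$. By Lemma~\ref{lem:truth}, the solution of this task
defines~$Y$. By \eqref{eq:closure} it is over~$A'$.
\end{proof}

\section{Independence for $\NEXP$}\label{sec:nexp}

\subsection{A formula that can define any set}

We attach indices to inputs by the cover-free family of Kautz and
Singleton~\cite{KS}. Let $x$ have length $m\ge3$, and let $Q$ be the least
prime above~$m^2$. Let $P_x$ be the polynomial over $\F_Q$ whose coefficients
are the $m$ bits of~$x$. Put
\[
I(x):=\{\langle m,a,P_x(a)\rangle\mid a<Q\}.
\]
There is $c_0\in\N$ such that $m\le j\le m^{c_0}$ for all $j\in I(x)$. If
$x'\ne x$, then $I(x)$ and $I(x')$ share fewer than $m$ elements, and none if
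the lengths differ. So $I(x)$ is not covered by $m$ other sets~$I(x')$.

Writing $Y_j$ for the $j$-th section of~$Y$, define the $\hS$-formula
\[
\theta(x)\ :=\ \exists_2Y\ \big(|x|\ge3\ \wedge\ \forall j{\in}I(x)\ \Sol(j,Y_j)\big).
\]
In the standard model $\theta$ defines the empty set.

Let $M_{\ge n}:=\{x\in M\mid |x|\ge n\}$. For a finite $Z\subseteq M_{\ge n}$,
the set $I(Z):=\bigcup_{x\in Z}I(x)$ is a support. Here and below, finite
means of standard size. For an arbitrary $X\subseteq M_{\ge n}$ put
\[
\X[X]\ :=\ \bigcup\big\{\X_{I(Z)}\mid Z\subseteq X\text{ finite}\big\}.
\]

\begin{lemma}\label{lem:coding}
For every $X\subseteq M_{\ge n}$, the structure $(M,\X[X])$ is a model
of~$\V^*$. For $x\in M_{\ge n}$, it satisfies $\theta(x)$ if and only if
$x\in X$.
\end{lemma}

\begin{proof}
The union is directed, and the numbers do not change. Every axiom of $\V^*$
can be written with universal quantifiers, followed by at most one existential
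set quantifier, followed by a formula without set quantifiers. So the axioms
pass from the models in Proposition~\ref{prop:models}(a) to the union.

If $x\in X$, then $\X_{I(x)}$ contains a witness for~$\theta(x)$, by
Proposition~\ref{prop:models}(b). Conversely, let $\X_{I(Z)}$ contain a
witness, where $Z\subseteq X$ is finite. It then contains the sections of the
witness, so the same proposition gives $I(x)\subseteq I(Z)$. As $|x|$ is
nonstandard, this forces $x\in Z$.
\end{proof}

\subsection{Consistency of the collapse}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
Take $h(j):=j$, so that $L_j\ge2^j$. Let $\varphi_0,\varphi_1,\ldots$ list the
$\Sigma^{1,b}_\infty$-formulas with the single free variable~$x$. Choose $d_i$
for $\varphi_i$ by (A1), and put
\[
\ell_i(x):=(|x|+2)^{d_i},\qquad
\mu_i(e,x):=\big\langle i,e,x,2^{\ell_i(x)^2}\big\rangle .
\]
Each $\mu_i$ is a polynomial-time function, and its value determines $i$, $e$
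and~$x$.

We define $X\subseteq M_{\ge n}$ through its parts
$X_r:=\{z\in X\mid |z|<n^{2^r}\}$, by recursion on $r\in\N$. Note that
$X_0=\emptyset$. Given~$X_r$, let $z$ satisfy $n^{2^r}\le|z|<n^{2^{r+1}}$. Put
$z$ into $X$ if and only if
\[
z=\mu_i(e,x)\quad\text{and}\quad(M,\X[X_r])\models\varphi_i(x)
\quad\text{for some }i\in\N\text{ and }e,x\in M .
\]
Every element of $M_{\ge n}$ is considered at exactly one step.

\medskip
\noindent\emph{Claim:} If $\ell<n^{2^r}$, then $\X[X]$ and $\X[X_r]$ contain
the same subsets of $[0,2^\ell)$.

\medskip
Let $Y\subseteq[0,2^\ell)$ be in $\X_{I(Z)}$, with $Z\subseteq X$ finite. By
Proposition~\ref{prop:models}(c), $Y\in\X_{A'}$, where $A'$ consists of the
$j\in I(Z)$ with $L_j\le2^\ell$. If such a $j$ belongs to $I(z)$ with
$z\in Z$, then $|z|\le j\le\ell$, so $z\in X_r$. Hence
$A'\subseteq I(Z\cap X_r)$ and $Y\in\X[X_r]$. This proves the claim.

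\medskip
Now let $z=\mu_i(e,x)$ have length at least~$n$, and choose $r$ with
$n^{2^r}\le|z|<n^{2^{r+1}}$. Since $\ell_i(x)^2\le|z|$, we have
$\ell_i(x)<n^{2^r}$. By the claim and (A1), $\varphi_i(x)$ has the same truth
value in $(M,\X[X])$ as in $(M,\X[X_r])$. The definition of $X$ and
Lemma~\ref{lem:coding} now give
\[
(M,\X[X])\models\ \varphi_i(x)\leftrightarrow\theta(\mu_i(e,x)).
\]
The condition $|z|\ge n$ holds if $e=2^n$, and also if $|x|\ge n$. So
$\psi(e,x):=\theta(\mu_i(e,x))$ is as required for~$\varphi_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Apply Theorem~\ref{thm:collapse} to $\varphi=\neg\Acc$. By (A2), there is an
explicit $\NEXP$-machine $N$ that provably accepts $\langle e,x\rangle$ if and
only if $\psi(e,x)$. Choose $c$ for $N$ by (A3). Then $N$ and $e=2^n$ witness
$\kappa^c$ in the model.
\end{proof}

\subsection{Consistency of the separation}

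For the other half we keep the numbers and the generic assignment, and change
only~$X$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\psi_0(x),\psi_1(x),\ldots$ list the $\hS$-formulas with number
parameters from~$M$. We build increasing sequences of finite sets
$Z_i,Z'_i\subseteq M_{\ge n}$ with $Z_i\cap Z'_i=\emptyset$, starting from
empty sets.

At step~$i$, pick $x_i\in M_{\ge n}$ outside $Z_i\cup Z'_i$. Suppose there is
a finite $Z\supseteq Z_i$, disjoint from~$Z'_i$, with
$(M,\X[Z])\models\psi_i(x_i)$. Then put $Z_{i+1}:=Z\cup\{x_i\}$ and
$Z'_{i+1}:=Z'_i$. Otherwise put $Z_{i+1}:=Z_i$ and
$Z'_{i+1}:=Z'_i\cup\{x_i\}$.

Let $X:=\bigcup_iZ_i$, and work in $(M,\X[X])$. In the first case,
$\psi_i(x_i)$ and $\theta(x_i)$ are both true. In the second case,
$\theta(x_i)$ is false. So is $\psi_i(x_i)$, because a witness would lie in
$\X[Z_k]$ for some $k\ge i$, and $Z_k$ would have qualified as~$Z$. Thus no
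$\psi_i$ defines~$\neg\theta$.

By (A2) and (A3), $\theta$ provably reduces to $\Acc$ by a polynomial-time
function. So any $\kappa^c$ would give a $\hS$-definition of $\neg\theta$ with
number parameters. Hence all $\kappa^c$ fail.
\end{proof}

\section{Barely superpolynomial time}\label{sec:ntime}

Sections~\ref{sec:forcing} and 4.1 apply to every admissible~$h$, however
slowly it grows. It remains to choose $h$ so that the networks are small.

\begin{proof}[Proof of Theorem~\ref{thm:coding}]
Given~$g$, take
$h(j):=\big\lfloor\sqrt{g(\lfloor j^{1/c_0}\rfloor)}\big\rfloor$. This is
admissible. If $|x|=m$ and $j\in I(x)$, then $j\le m^{c_0}$, so the vertex
names of $G_j$ are below
\[
j^{h(j)^2}\le m^{c_0\,g(m)}.
\]
The number quantifiers of $\theta(x)$ range over $I(x)$ and over these names.
So (A2) gives a machine for $\theta$ with running time $m^{O(g(m))}$. Now
apply Lemma~\ref{lem:coding}.
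\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ntime}]
Take $h$ as in the previous proof, and let $\varphi_0,\varphi_1,\ldots$ list
the $\hS$-formulas with the single free variable~$x$. Put $X_0:=\emptyset$ and
\[
X_{r+1}:=\big\{\langle i,x\rangle\ \big|\ i\in\N,\ x\in M_{\ge n},\
(M,\X[X_r])\models\varphi_i(x)\big\}.
\]
Adding sets preserves the truth of $\hS$-formulas, so this sequence is
increasing. Let $X$ be its union. Then $\X[X]=\bigcup_r\X[X_r]$. Hence, for
$x\in M_{\ge n}$, the formula $\varphi_i(x)$ holds in $(M,\X[X])$ if and only
if $\langle i,x\rangle\in X$. By Lemma~\ref{lem:coding}, this is equivalent to
$\theta(\langle i,x\rangle)$.

For fixed $i$ and large~$x$, the pair $\langle i,x\rangle$ has length at most
$|x|^2$. To absorb this increase, run the argument with the admissible
function $m\mapsto g(\lfloor\sqrt m\rfloor)$ in place of~$g$. Then (A2) gives
a machine for $\theta(\langle i,x\rangle)$ with running time
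$|x|^{O(g(|x|))}$.
\end{proof}

\begin{remark}
The method has three limits. First, it does not reach polynomial time. The
numbers of our models satisfy all true $\Pi_1$-sentences, and the new
accepting computations are sets, as they are in~\cite{ABM}. So we obtain
nothing on $\NP$ versus $\coNP$ in~$\T_2$, and the consistency of
$\NP\not\subseteq\Ppoly$ with $\S^1_2$ remains open. Second, we do not obtain
a model of $\NEXP\subseteq\Ppoly$. Third, each set in our models involves only
finitely many members of~$X$, so in general the witnesses for different inputs
cannot be collected into one set. Such failures of replacement were studied by
Cook and Thapen~\cite{CT}. Theorem~\ref{thm:coding} is false for~$\U^1_2$,
since the choice $X=\{2^n+i\mid i\in\N\}$ contradicts length induction for
$\hS$-formulas. We do not know whether Theorem~\ref{thm:main}(a) holds for
$\V^0_2$ with replacement.
\end{remark}

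\end{document}
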